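\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\dTh}{\dot\Theta}

\begin{document}

\title[]{Bordered Hankel determinants and the arctic curve of the twenty-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Debin, Di Francesco and Guitter used the heuristic tangent method to predict the arctic curve of the twenty-vertex model, the ice model on the triangular lattice, with domain wall boundary conditions. The curve has six arcs, four of which bound frozen regions that are not cut off by an outermost path. We prove the prediction for the uniform measure, and for all integrable weights with $\Delta<1$ that treat rows and columns alike. For the other integrable weights with $\Delta<1$ we determine each of the six frozen regions on its own side of the main diagonal. The exact input is the evaluation of a bordered determinant as an integral transform of an orthogonal polynomial. No correlation inequality is used.
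\end{abstract}

\subjclass[2020]{82B20, 82B23, 60K35, 42C05}
\maketitle

With domain wall boundary conditions the partition function of the six-vertex model on an $N\times N$ grid is, by Izergin's formula \cite{ICK}, an elementary multiple of the Hankel determinant
\begin{equation}
 I_N(t)=\det\big[\varphi^{(i+j)}(t)\big]_{0\le i,j<N},\qquad
 \varphi(t)=\frac{s(\lambda)}{s(t)s(\lambda-t)}
\label{hankel}
\end{equation}
(the function $s$ and the parameter $\lambda$ are specified below). Altering the weights in a boundary row puts a border on this determinant \cite{BPZ}. From its asymptotics Colomo, Pronko and Zinn-Justin \cite{CP,CPZ} predicted the arctic curve, which separates the frozen corners of a large random configuration from the rest. Colomo and Sportiello \cite{CS} turned the prediction into a general heuristic, the tangent method, and Aggarwal \cite{Ag} justified it at the ice point by monotone couplings. The six-vertex arctic curve has since been established for a range of weights containing the antiferroelectric regime and part of the disordered one \cite{Edge}. See \cite{Bu,BO} for the limit shape.

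The ice rule on the triangular lattice allows twenty vertices. Di Francesco and Guitter \cite{DG} introduced domain wall boundary conditions for this model, and with Debin \cite{DDG} they predicted its arctic curve. For the uniform measure, scaled to the unit square, two of the six arcs are the envelopes of the lines
\begin{align}
 x\cos\chi+y\sin\chi&=\tfrac{2}{\sqrt3}\sin\tfrac{\pi+2\chi}{3},&& 0\le\chi\le\tfrac\pi2,
\label{unif:a}\\
 x\cos\chi+(x+y-1)\sin\chi&=\tfrac{2}{\sqrt3}\sin\tfrac{\pi+2\chi}{3},&& -\tfrac\pi2\le\chi\le0,
\label{unif:b}
\end{align}
and the others are their reflections in the diagonals of the square. To our knowledge no part of this prediction has been proved. The sheared arc (\ref{unif:b}) poses a particular difficulty, since the level line which traces it runs through the liquid region for much of its length and so is not an outermost path. Is the prediction correct? Proposition \ref{main} and Corollary \ref{sym} show that it is, and treat the integrable weights at the same time.

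We start from an observation of Witte \cite{Wi} on the Ising model. A bordered determinant is an integral transform of an orthogonal polynomial of the unbordered system. The parameter in the border plays the role of spectral variable, and the determinant inherits the linear equations of that system. Here those equations bound the weight of paths inserted in a frozen region, which shows that the region is no larger than predicted. This is a rigorous form of Sportiello's doubly refined tangent method, described in \cite{Ag,DR}. The opposite bound comes from deleting paths. It uses the action functional of \cite{DGR} and a form of the factorisation property proposed in \cite{DR}. The six-vertex curve is needed as an intermediate step for all $\Delta<1$, and the same argument supplies it.

Let $s(t)$ be $\sin t$ with $0<\lambda<\pi$, or $t$ with $\lambda=2$, or $\sinh t$ with $\lambda>0$. A \emph{wire} is an oriented curve, cut into edges by its crossings with other wires. Each edge is empty or carries one particle, and particles are conserved at crossings. A crossing with parameter $t\in(0,\lambda)$ has weight $1$ if it is empty or doubly occupied. If it carries one particle its weight is
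\begin{equation}
 e^{L(t)}:=\frac{s(t)}{s(\lambda-t)}\quad\text{or}\quad\frac{s(\lambda)}{s(\lambda-t)},
\label{wts}
\end{equation}
according as the particle stays on its wire or changes wire. These are the six-vertex weights $b/a$ and $c/a$ with $\Delta=-\cos\lambda$, $-1$, $-\cosh\lambda$, and $L'=\varphi$. Three wires crossing with parameters $t,t+t',t'$ satisfy the Yang--Baxter equation \cite{Ba82}.

The twenty-vertex model has vertices $(i,j)$, $1\le i,j\le n$. Through each pass a row oriented east, a column oriented south and a diagonal oriented south-east. Fix $p,q>0$ with $u:=p+q<\lambda$. Displacing the diagonal slightly resolves a vertex into three crossings, with parameters $p$ (row and diagonal), $u$ (row and column) and $q$ (diagonal and column). The weight of the vertex is the sum over the states of the three inner edges. These are the integrable weights of \cite{Kel,Ba82}, and for $s=\sin$ they form the family studied in \cite{DDG}. At $\lambda=3\pi/4$, $p=q=\pi/4$ all twenty weights equal $1$.

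The external edges are occupied on the left and bottom sides, and empty on the top and right sides. The two ends of the main diagonal $i+j=n+1$ are both occupied ($\iota=1$) or both empty ($\iota=0$). Reflection in $i=j$, with orientations reversed, exchanges $p$ and $q$. A half-turn, with orientations reversed and particles exchanged with holes, replaces $\iota$ by $1-\iota$. It is therefore enough to study the triangle $\cU=\{i+j\ge n+1+\iota\}$.

A vertex is in state $\emptyset$, $V$ or $H$ if its occupied edges are none, the two vertical ones, or the two horizontal ones. We call $(i,j)\in\cU$ \emph{$\sigma$-frozen} if all $(i',j')\in\cU$ in the following sector are in state $\sigma$:
\begin{gather*}
 \emptyset:\ i'\ge i,\ j'\ge j;\qquad
 V:\ i'\ge i,\ i'+j'\le i+j;\\
 H:\ j'\ge j,\ i'+j'\le i+j .
\end{gather*}

Three more functions will be needed. In the first two cases for $s$ put $f(t)=\frac\lambda\pi\sin\frac{\pi t}\lambda$ and $\vartheta\equiv1$. In the third put $f(t)=\frac\lambda\pi\vartheta_1(\frac{\pi t}\lambda)/\vartheta_1'(0)$ and $\vartheta=\vartheta_4$, with nome $e^{-\pi^2/\lambda}$. Let $\Psi=(\log(f/s))'$. The function $\log(f/s)$ is even and strictly concave on $(-\lambda,\lambda)$. This is elementary in the first two cases. In the third, Jacobi's transformation shows that $f/s$ is proportional to $e^{-t^2/\lambda}\prod_{k\ge1}(1-e^{2t-2k\lambda})(1-e^{-2t-2k\lambda})$. Hence $\Psi<0$ and $f$ is strictly log-concave on $(0,\lambda)$. Also $(\log\varphi)''>0$, the functions $f$ and $\varphi$ are invariant under $t\mapsto\lambda-t$, and
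\begin{equation}
 L(\lambda-t)=-L(t),\qquad \Psi(\lambda-t)=-\Psi(t)-\varphi(t).
\label{cross}
\end{equation}

We first reduce the problem to three auxiliary models on the $n\times n$ grid. In each, the rows are oriented east and have \emph{rapidity} $\alpha\in(0,\lambda)$, and the columns are oriented north and have rapidity $0$. A particle enters on every row from the left and leaves on every column at the top. All other external edges are empty.
\begin{itemize}
\item[O.] There are no other wires.
\item[A.] Diagonals of rapidity $\beta\in(0,\alpha)$, oriented north-east, pass through the vertices with $i-j\ge\iota$.
\item[B.] Diagonals of rapidity $\beta\in(\alpha,\lambda)$, oriented south-east, pass through the vertices with $i+j\ge n+1+\iota$.
\end{itemize}
If a wire of rapidity $r_1$ crosses one of rapidity $r_2$ from its left to its right, the parameter is $r_1-r_2$. Triple points are resolved as before. The next statement is Baxter's $Z$-invariance \cite{Ba78}, which was applied to the twenty-vertex partition function in \cite{DG}.

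\begin{proposition}\label{sweep}
{\rm(i)} The twenty-vertex configuration on $\cU$ has the same law as in model A with $(\alpha,\beta)=(u,q)$, after the reflection $j\mapsto n+1-j$. It also has the same law as in model B with $(\alpha,\beta)=(\lambda-u,\lambda-q)$, after particles and holes are exchanged on the columns.

{\rm(ii)} For arbitrary rapidities of the rows and columns, erasing the diagonals leaves the partition function of A unchanged. It divides that of B by $e^{L(\beta-r)}$ for each crossing of a diagonal with a column of rapidity $r$.

{\rm(iii)} In B the configuration below the lowest diagonal has the same law as in O.
\end{proposition}
\begin{proof}
Use the Yang--Baxter equation to move the lowest diagonal with occupied ends across the vertices beneath it, until it passes outside the south-west corner. There conservation forces all its crossings to be doubly occupied, so it may be erased. Repeat this for the other diagonals with occupied ends. No vertex of $\cU$ is touched, and what remains is the reflection of A. Reversing the columns and exchanging their particles and holes interchanges $a$ and $b$ at their crossings, that is $t\mapsto\lambda-t$. This gives B.

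In A move the diagonals out through the south-east corner, where all their crossings are forced to be empty. In B move them out through the north-east corner. There each crossing with a row is empty, and each crossing with a column has one particle staying on the column. This proves (ii) and (iii).
\end{proof}
The proof of (ii) applies to any non-crossing family of wires with empty ends which cut off the corner in question.

Next we recall what is known about (\ref{hankel}). One has $\varphi(t)=\int e^{tx}\mu(dx)$ for $0<t<\lambda$, see \cite{ZJ}. The measure $\mu$ is bounded above and below by multiples of $e^{-\lambda\max(x,0)}$ times Lebesgue measure, or times counting measure on $2\mathbb Z$ when $s=\sinh$. Let $P_k(x;t)$ be the monic orthogonal polynomials for $e^{tx}\mu(dx)$. Their squared norms are $\kappa_k^{-2}=I_{k+1}/I_k$, and we put $R_k=I_{k+1}I_{k-1}/I_k^2$.

With row rapidities $r_i$ and column rapidities $c_j$ the partition function of O is \cite{ICK}
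\begin{equation}
 \pm\frac{\prod_{i,j}s(r_i-c_j)}{\prod_{i<j}s(r_i-r_j)s(c_i-c_j)}\det[\varphi(r_i-c_j)].
\label{izergin}
\end{equation}
For $N$ rows of rapidity $t$ and $N$ columns of rapidity $0$ this becomes $Z_N(t)=s(t)^{N^2}I_N(t)/\prod_{j<N}j!^2$. The theorems of Bleher with Fokin \cite{BF}, Bothner \cite{BB} and Liechty \cite{BL} state, in the three cases respectively, that for each fixed $t\in(0,\lambda)$ there are $C>0$ and $\varrho$ such that
\begin{equation}
 Z_N(t)=CN^{\varrho}\,\vartheta(N\omega)\big(s(t)/f(t)\big)^{N^2}(1+o(1)),\qquad\omega=\pi t/\lambda .
\label{bleher}
\end{equation}

If the last row of $I_{k+1}(t)$ is replaced by $(\varphi^{(j)}(v))_{0\le j\le k}$, the resulting bordered determinant is $I_k(t)\epsilon_k(t,v)$, where
\[
 \epsilon_k(t,v)=\int P_k(x;t)e^{vx}\mu(dx).
\]
As in \cite{Wi} there is a deformation variable, $t$, and a spectral variable, $v$. Put $\psi_k(v)=\kappa_k(\alpha)\epsilon_k(\alpha,v)$. Differentiating the orthogonality relations gives $\partial_tP_k=-R_kP_{k-1}$. This and the three-term recurrence yield
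\begin{equation}
 \partial_t\epsilon_k=-R_k\epsilon_{k-1},\qquad
 \psi_k'=R_{k+1}^{1/2}\psi_{k+1}+b_k\psi_k+R_k^{1/2}\psi_{k-1},
\label{lax}
\end{equation}
where $b_k$ is the diagonal recurrence coefficient. The exponential rate below was predicted in \cite{CP,CPZ}. Finer results for $v$ near $\alpha$ are in \cite{GL}.

\begin{proposition}\label{border}
For $\alpha<v<\lambda$ we have $0\le\psi_k(v)\le g(v)^ke^{o(k)}$, where $g(v)=f(v-\alpha)/f(v)$. Moreover $R_k=O(k^2)$ and $b_k=O(k)$, locally uniformly in $t$.
\end{proposition}
\begin{proof}
Each interval $[2j,2j+1]$ with $0\le j\le k$ has mass at least $e^{-Ck}$, so it contains a point where $|\kappa_kP_k|\le e^{Ck}$. Lagrange interpolation gives $|\kappa_kP_k(x)|\le e^{C'k}(1+|x|/k)^k$. The weight decays exponentially, so for large $M$ the region $|x|>Mk$ contributes at most $1$ to
\[
 \int x^2\kappa_k^2P_k^2\,e^{tx}\mu(dx)=R_{k+1}+b_k^2+R_k .
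\]
This proves the last assertion.

Since $\epsilon_0=\varphi(v)$ and $\epsilon_k(v,v)=0$ for $k\ge1$, the first equation in (\ref{lax}) gives
\begin{equation}
 \epsilon_k(\alpha,v)=\varphi(v)\int_{\alpha<t_k<\dots<t_1<v}\prod_{i=1}^kR_i(t_i)\,dt_i .
\label{iter}
\end{equation}
By (\ref{bleher}), $R_k/\bar R_k\to1$ for each $t$, where
\[
 \bar R_k=\frac{k^2}{f(t)^2}\frac{\vartheta((k+1)\omega)\vartheta((k-1)\omega)}{\vartheta(k\omega)^2}.
\]
Define
\[
 \bar\epsilon_k(t)=k!\,B(t)^k\,\frac{\vartheta(k\omega+\pi v/\lambda)}{\vartheta(k\omega)},\qquad
 B(t)=\frac{f(v-t)}{f(t)f(v)} .
\]
The equation $\partial_t\bar\epsilon_k=-\bar R_k\bar\epsilon_{k-1}$ is the classical identity
\[
 \frac{\vartheta_1'}{\vartheta_1}(a)+\frac{\vartheta_1'}{\vartheta_1}(b)
 +\frac{\vartheta_4'}{\vartheta_4}(c)-\frac{\vartheta_4'}{\vartheta_4}(a+b+c)
 =\frac{\vartheta_1'(0)\vartheta_1(a+b)\vartheta_4(c+a)\vartheta_4(c+b)}
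       {\vartheta_1(a)\vartheta_1(b)\vartheta_4(c)\vartheta_4(a+b+c)}
\]
at $a=\omega$, $b=\pi(v-t)/\lambda$, $c=k\omega$, or its trigonometric limit. Also $\bar\epsilon_0$ is constant, and $\bar\epsilon_k(v)=0$ for $k\ge1$. So with $\bar R_i$ in place of $R_i$ the integral in (\ref{iter}) is $O(k!B(\alpha)^k)$.

We have $R_i\le C\bar R_i$ on $[\alpha,v]$. Given $\eta,\delta>0$, Egorov's theorem gives $R_i\le(1+\eta)\bar R_i$ for large $i$, outside a set $\Omega$ of measure at most $\delta$. The part of (\ref{iter}) in which at most $\eta k$ variables lie in $\Omega$ is $O(C^{\eta k}(1+\eta)^kk!B(\alpha)^k)$. The other part has volume at most $C^k\delta^{\eta k}/k!$ and integrand at most $C^kk!^2$, so it is smaller still when $\delta$ is small. Thus $\epsilon_k(\alpha,v)\le k!B(\alpha)^ke^{o(k)}$. Finally $\kappa_k(\alpha)=f(\alpha)^ke^{o(k)}/k!$ by (\ref{bleher}).
\end{proof}

To state the consequence in one form for all three models, define on the unit square
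\begin{equation}
 \Theta_v(x,y)=xL(v)-yL(v-\alpha)+
 \begin{cases}
  0&\text{in O},\\
  +zL(v-\beta),\quad z=(x-y)_+&\text{in A},\\
  -zL(v-\beta),\quad z=(x+y-1)_+&\text{in B}.
 \end{cases}
\label{theta}
\end{equation}
Dots will denote derivatives in $v$. A value $v\in(\alpha,\lambda)$ is \emph{admissible} at a point, except that in B we also require $v>\beta$ at points with $x+y\ge1$. Put
\[
 G(v)=\log\frac{s(v)g(v)}{s(v-\alpha)},\qquad G(\alpha)=\log\frac{s(\alpha)}{f(\alpha)} .
\]
Direct substitution and (\ref{cross}) give
\begin{gather}
 G(v)+G(\lambda+\alpha-v)=L(v)-L(v-\alpha),
\label{Gsym}\\
 G'(v)=\Psi(v-\alpha)-\Psi(v)=\varphi(v)+\Psi(v-\alpha)+\Psi(\lambda-v)<\varphi(v).
\label{Gprime}
\end{gather}
Let $\cA^*=2G(\alpha)$ in O and A, and $\cA^*=2G(\alpha)+L(\beta)$ in B. Then $\Theta_v(1,1)-G(v)\to\cA^*-G(\alpha)$ as $v\to\lambda$. Let $M_k$ be the model restricted to the columns $i\le n-k$ and the rows $j>k$, with the same type of boundary conditions.

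\begin{corollary}\label{ratio}
Fix $k$ and $m$. Then $Z[M_k]/Z[M_0]=\exp(-kn\cA^*+o(n))$.

Let $\alpha<v'<v''<\lambda$, with $v''>\beta$ in B. Form $M'$ by attaching $m$ rows of rapidity $v'$ below $M_k$ and $m$ columns of rapidity $v''-\lambda$ to its right. Continue the diagonals so that each new column meets $n+O(1)$ of them. Then
\begin{equation}
 Z[M']/Z[M_k]\le\exp\Big(mn\big[\Theta_{v''}(1,1)-G(v'')+G(v')\big]+o(n)\Big).
\label{refined}
\end{equation}
\end{corollary}
\begin{proof}
The first statement follows from (\ref{bleher}) and Proposition \ref{sweep}(ii). For the second put $N=n-k$ and $w=\lambda+\alpha-v''$, and consider model O. Take the confluent limit of (\ref{izergin}), and then the Schur complement of the block $I_N(\alpha)$. Up to a factor independent of $N$, the ratio is
\[
 \left[\frac{s(v')s(w)}{s(v'-\alpha)s(w-\alpha)}\right]^{mN}
 \det\Big[\partial_{v'}^i\partial_w^j\Big(\varphi(v'+w-\alpha)-\sum_{l<N}\psi_l(v')\psi_l(w)\Big)\Big]_{0\le i,j<m}.
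\]

The function $g$ is strictly increasing and $g(v)g(\lambda+\alpha-v)=1$. So $g(v')g(w)<1$ on the region $v',w\ge\alpha$, $v'+w<\lambda+\alpha$. By (\ref{iter}), $\psi_l/\varphi$ is non-decreasing in $v$, which makes the bound of Proposition \ref{border} locally uniform. By (\ref{lax}) the bound extends to derivatives of any fixed order. Hence $S=\sum_{l\ge0}\psi_l(v')\psi_l(w)$ converges on this region together with its derivatives.

The recurrence in (\ref{lax}) is symmetric, so $\partial_{v'}S=\partial_wS$. Evaluating at $v'=\alpha$ then gives $S=\varphi(v'+w-\alpha)$. The entries of the determinant are therefore derivatives of the tail $\sum_{l\ge N}$, and are at most $(g(v')g(w))^Ne^{o(N)}$ in modulus. This bounds the ratio by $\exp(mN[G(v')+G(w)]+o(N))$, which is (\ref{refined}) by (\ref{Gsym}). Models A and B follow from Proposition \ref{sweep}(ii), since $L(\beta+\lambda-v'')=-L(v''-\beta)$.
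\end{proof}

We come now to the geometry. At a doubly occupied crossing, called a \emph{contact}, let both particles change wire. A configuration is then a family of non-crossing paths $\Gamma_1,\dots,\Gamma_n$, with $\Gamma_j$ entering on row $j$ and leaving on column $n+1-j$. Only consecutive paths have contacts, and removing $\Gamma_1,\dots,\Gamma_k$ leaves a configuration of $M_k$.

The \emph{time} $T=2x+y$ increases along every wire. Let $\cC$ be the set of curves in the unit square from $(0,0)$ to $(1,1)$, parametrised by $T\in[0,3]$, along which $x$ and $y$ (in B, $x$ and $x+y$) are non-decreasing. It is compact in the uniform norm. For fixed $j$ we regard $\Gamma_j$ as an element of $\cC$, after scaling by $1/n$ and an adjustment of order $1/n$. ``To the right'' means larger $x$ at equal $T$. The function $\dTh_v$ increases strictly to the right, and we set
\[
 \ell_\gamma(v)=\max_{\gamma}\dTh_v .
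\]

The function $\Theta_v$ comes from a discrete exponential of the kind used in \cite{Ken}. For an edge $e$ on a wire of rapidity $r$ put
\[
 h_v(e)=\frac1{s(v-r)}\prod e^{-L(v-r')},
\]
where $r'$ runs over the rapidities of those wires which have on their right the face to the left of $e$. In B with $v\le\beta$ we use this only below the diagonals, and omit them from the product. After removal of a factor independent of $e$, we have $\log h_v=-n\Theta_v+O(1)$ and $\partial_v\log h_v=-n\dTh_v+O(1)$ at the scaled position of $e$.

At a crossing with rapidities $r_1>r_2$, the ratio $h_v(e')/h_v(e)$ for a step from wire $1$ to $1$, $1$ to $2$, $2$ to $2$ and $2$ to $1$ is respectively
\[
 e^{-L(v-r_2)},\qquad\frac{s(v-r_1)}{s(v-r_2)},\qquad
 e^{L(v-r_1)},\qquad\frac{s(\lambda-v+r_2)}{s(\lambda-v+r_1)} .
\]
Now use the identity $s(\lambda-t)s(t')-s(t)s(\lambda-t')=s(\lambda)s(t'-t)$. It shows that the one-particle weights $W(e,e')$ of (\ref{wts}) satisfy
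\begin{equation}
 \sum_{e'}W(e,e')h_v(e')=h_v(e).
\label{harm}
\end{equation}
It also shows that at a contact the product of the two ratios is
\begin{equation}
 e^{L(v-r_1)-L(v-r_2)}=1-\frac{s(\lambda)s(r_1-r_2)}{s(v-r_2)s(\lambda-v+r_1)}\le\theta<1,
\label{kill}
\end{equation}
with $\theta$ independent of $v$. In this gauge the model is a stochastic six-vertex model \cite{GS} which loses mass at every contact.

\begin{proposition}\label{insert}
Let $v$ be admissible everywhere, let $\ell_0<G'(v)$, and fix $j$. Then $\Pr(\ell_{\Gamma_j}(v)\le\ell_0)$ decays faster than any exponential in $n$.
\end{proposition}
\begin{proof}
The paths $\Gamma_1,\dots,\Gamma_{j-1}$ have $e^{O(n)}$ possible positions, and change the weight by a factor $e^{O(n)}$. So it suffices to treat the outermost path of $M_k$ with $k=j-1$. We may assume that $\ell_0\ge\dTh_v$ at $(0,0)$ and at $(1,1)$, since otherwise the event is empty. Choose $\ell_1\in(\ell_0,G'(v))$. By (\ref{Gprime}), $\ell_1<\dTh_v(1,0)$. For $\ell\in(\ell_0,\ell_1)$ the set $\dTh_v=\ell$ is then a segment, or in B two segments. It joins an interior point $Q_0$ of the bottom side to an interior point $Q_1$ of the right side.

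By (\ref{harm}), $W(e,e')h_v(e')/h_v(e)$ is a Markov kernel. Start the chain on a column at $nQ_0$ and stop it when it leaves the grid, which takes $O(n)$ steps. Differentiating (\ref{harm}) in $v$ shows that $\partial_v\log h_v$ is a martingale with bounded increments. By Doob's inequality, with probability tending to one the chain stays within $O(n^{2/3})$ of the level set, and so leaves near $nQ_1$. The total weight of such paths is therefore $\exp(n[\Theta_v(Q_1)-\Theta_v(Q_0)]+o(n))$.

Form $M'$ with $v'=v-\eta$ and $v''=v+\eta$. Continue the diagonals horizontally across the new columns, and in A also vertically across the new rows. All weights of $M'$ are positive. Choose $m$ distinct levels in $(\ell_0,\ell_1)$. To a configuration of $M_k$ lying in $\dTh_v\le\ell_0$ add $m$ paths as follows. The $i$-th runs along the $i$-th new row, turns north to $nQ_0$, follows the $i$-th level set as above, and then goes straight on to the $i$-th new column, which it follows to the top. These paths meet neither each other nor the old ones. Each contributes a total weight whose logarithm, divided by $n$, tends to
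\begin{multline*}
 \Theta_{v'}(Q_0)+[\Theta_v(Q_1)-\Theta_v(Q_0)]+[\Theta_{v''}(1,1)-\Theta_{v''}(Q_1)]\\
 \ge\Theta_{v''}(1,1)-2\eta\ell_1-O(\eta^2).
\end{multline*}
Comparison with (\ref{refined}) bounds the probability by
\[
 \exp\big(-mn[2\eta(G'(v)-\ell_1)-O(\eta^2)]+o(n)\big).
\]
Fix a small $\eta$. The result follows because $m$ is arbitrary.
\end{proof}

For the opposite bound define the \emph{action} of a curve, or of part of one, by
\[
 \cA(\gamma)=\int\inf_v\frac{d}{dT}\Theta_v(\gamma(T))\,dT,
\]
where $v$ runs over the values admissible at $\gamma(T)$.

\begin{proposition}\label{upper}
Let $\gamma_1,\dots,\gamma_j\in\cC$ and $0\le T_0<3$. Let the real number $\cA_0$ exceed the sum of the actions of these curves on $[T_0,3]$. Then $(\gamma_1,\dots,\gamma_j)$ has a neighbourhood on which
\[
 \sum W\theta^{-\nu}\le e^{n\cA_0}
\]
for large $n$. The sum is over the families formed by the parts of $\Gamma_1,\dots,\Gamma_j$ after time $nT_0$. Here $W$ is the weight of the family with all other edges empty, and $\nu$ is its number of contacts.
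\end{proposition}
\begin{proof}
We may assume that the $\gamma_i$ are ordered from right to left. Divide $[T_0,3]$ into equal closed intervals. In each, group the indices into clusters by joining $i$ to $i+1$ if $\gamma_i$ and $\gamma_{i+1}$ meet in that interval. In a small neighbourhood different clusters have no contacts, so the weight factorises.

Consider one cluster in one interval, and let $v$ be admissible along its curves. Applying (\ref{harm}) and (\ref{kill}) one crossing at a time gives
\[
 \sum W\theta^{-\nu}\prod_i h_v(e_i')/h_v(e_i)\le1,
\]
where the initial edges $e_i$ are fixed and the $e_i'$ are the final edges. The choice of the initial edges costs a polynomial factor. Up to an error which is as small as we please, the exponential rate of the whole sum is thus at most
\begin{equation}
 \sum_{\rm intervals}\ \sum_{\rm clusters}\ \inf_v\sum_{i}\big(\text{increment of }\Theta_v\text{ along }\gamma_i\big).
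\label{riemann}
\end{equation}

For almost every $T$ the coordinates $x,y,z$ of all the $\gamma_i$ are differentiable. Curves which coincide at such a $T$ have equal derivatives there, because they are ordered. For a fine enough division the clusters of the interval containing $T$ are the classes of curves coinciding at $T$, and the values of $v$ available to them are those admissible at $T$. A fixed $v$ gives a uniform upper bound. By Fatou's lemma the upper limit of (\ref{riemann}), as the division is refined, is at most the sum of the actions.
\end{proof}

The action is controlled by $\ell_\gamma$. Take the increment of $\dTh_v$ between two points of a curve in $\cC$, and divide it by $\varphi(v-\beta)$ in A, or by $\varphi(v-\alpha)$ in O and B. The result is non-decreasing in $v$, because $\varphi$ is log-convex. Hence the last point of $\gamma$ at which $\dTh_v$ is maximal moves forward as $v$ increases.

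Let $\gamma$ now be a part of a curve, running from $Q$ to $Q'$, along which $[v',v'']$ is admissible. Take $v'=v_0<\dots<v_J=v''$, with corresponding last maximisers $Q_0,\dots,Q_{J-1}$. Bound the action using $v_0$ up to $Q_0$, and $v_{i+1}$ from $Q_i$ to the next of these points or to $Q'$. This gives
\[
 \cA(\gamma)\le\Theta_{v''}(Q')-\Theta_{v'}(Q)-\sum_i[\Theta_{v_{i+1}}(Q_i)-\Theta_{v_i}(Q_i)],
\]
and on refining the partition
\begin{equation}
 \cA(\gamma)\le\Theta_{v''}(Q')-\Theta_{v'}(Q)-\int_{v'}^{v''}\ell_\gamma(v)\,dv .
\label{legendre}
\end{equation}

Put $v_c=(\lambda+\alpha)/2$. Let $v_*=\alpha$ in O and A, and $v_*=\max(\beta,v_c)$ in B. For $v_*<v<\lambda$ define the point $Q(v)$ by
\begin{equation}
 \dTh_v(Q)=G'(v),\qquad\ddot\Theta_v(Q)=G''(v),
\label{envelope}
\end{equation}
with $z=x-y$ in A and $z=x+y-1$ in B. These linear equations are non-degenerate. Indeed the ratio of the coefficients of $x$ and $y$ in $\dTh_v$ (in B, of $x$ and $z$) has non-zero derivative, since $(\log\varphi)''>0$.

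\begin{proposition}\label{curve}
In each of the three models there is a curve $\gamma^*\in\cC$ such that, for all $j$ and $\varepsilon>0$, the probability that $\|\Gamma_j-\gamma^*\|>\varepsilon$ is exponentially small in $n$. This curve contains the arc $\{Q(v)\}$, and $\ell_{\gamma^*}=G'$ on $(v_*,\lambda)$. After the arc it follows the side $x=1$. Before the arc it follows $y=0$ in O and A. In B it follows the curve of model O up to the point $Q_c$ where that curve meets $x+y=1$, and then follows this line to the start of the arc.
\end{proposition}
\begin{proof}
We treat O before B, and so may use its conclusion there. Model O is symmetric under $(x,y)\mapsto(1-y,1-x)$, and so is $\dTh_{v_c}=\varphi(v_c)(x-y)$. Hence $Q_c$ is the point $Q(v_c)$ of O. By (\ref{Gprime}) it equals $(1-y_c,y_c)$, with
\begin{equation}
 y_c=-\Psi(\lambda-v_c)/\varphi(\lambda-v_c)>0 .
\label{yc}
\end{equation}
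Let $T_c$ be its time. In B write $\gamma^-$ and $\gamma^+$ for the parts of a curve before and after $T_c$.

Let $\cG\subset\cC$ be the closed set on which $\ell_\gamma\ge G'$ throughout $(v_*,\lambda)$ and, in B, $\gamma^-$ coincides with the curve of O. By Propositions \ref{insert} and \ref{sweep}(iii) and compactness, each $\Gamma_j$ lies in any given neighbourhood of $\cG$ outside an event of exponentially small probability. On $\cG$ define
\[
 D(\gamma)=\int_{v_*}^\lambda(\ell_\gamma-G')\,dv\ge0 ,
\]
which is lower semicontinuous by Fatou's lemma. In B the monotonicity of the maximisers gives $\ell_{\gamma^-}=G'$ on $(\alpha,v_c]$, and $\ell_{\gamma^+}=\ell_\gamma$ on $(v_*,\lambda)$.

\emph{The functional $D$ has at most one zero.} If $D(\gamma)=0$ then $\ell_\gamma=G'$. At a maximiser $Q$ for a given $v$, the non-negative function $v\mapsto G'(v)-\dTh_v(Q)$ vanishes, and so does its derivative. In A every maximiser has $x\ge y$, and in B we take one on $\gamma^+$. So $Q=Q(v)$, and $\gamma$ contains the whole arc.

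Since $\varphi$ has poles at $0$ and $\lambda$, the first equation of (\ref{envelope}) and (\ref{Gprime}) show that $x\to1$ on the arc as $v\to\lambda$. Likewise $y\to0$ as $v\to\alpha$ in O and A. In B we have $z\to0$ as $v\to v_*$: this follows in the same way if $v_*=\beta$, and otherwise because $Q_c$ solves (\ref{envelope}) at $v_c$. The monotonicity of the coordinates now forces $\gamma$ to be the curve described in the statement.

\emph{Bounds on the action.} Let $\gamma\in\cG$, and let $v'\to v_*$, $v''\to\lambda$ in (\ref{legendre}). In O and A we obtain
\begin{equation}
 \cA(\gamma)\le\cA^*-D(\gamma).
\label{defect}
\end{equation}
In B we obtain
\begin{equation}
 \cA(\gamma^+)\le\cA^+-D(\gamma),\qquad
 \cA^+:=\cA^*-G(\alpha)+G(v_*)-\Theta_{v_*}(Q_c),
\label{defect+}
\end{equation}
where the term $zL(v-\beta)$ is omitted from $\Theta_v$ at points with $z=0$. Similarly $\cA(\gamma^-)\le\Theta_{v_c}(Q_c)-G(v_c)+G(\alpha)$. So (\ref{defect}) holds in B as well when $\beta\le v_c$. Assume for the moment that we are in one of the cases where (\ref{defect}) holds.

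\emph{Deleting paths.} Let $\nu_i\le9n$ be the number of contacts between $\Gamma_i$ and $\Gamma_{i+1}$. The weight of a configuration is at most $e^{C_1\nu_j}$ times the product of the weights of $(\Gamma_1,\dots,\Gamma_j)$ and of the remaining configuration of $M_j$. The constant $C_1\ge0$ depends only on (\ref{wts}). By Corollary \ref{ratio}, for any event $E$ determined by $\Gamma_1,\dots,\Gamma_j$,
\begin{equation}
 \big\langle 1_E\,\theta^{-\nu}e^{-C_1\nu_j}\big\rangle
 \le e^{-jn\cA^*+o(n)}\sum_EW\theta^{-\nu},\qquad\nu=\nu_1+\dots+\nu_{j-1}.
\label{delete}
\end{equation}
Let $F\subset\cC$ be a closed set containing no zero of $D$. Choose $d\in(0,1)$ with $D\ge3d$ on $F\cap\cG$. Apply Proposition \ref{upper} and (\ref{defect}) at each point of the compact set $\cG^j$. For any $k$ this gives a neighbourhood $U$ of $\cG$ with the following property. For $j\le k$ and large $n$, the left side of (\ref{delete}) is at most $e^{dn}$ when $E=\{\Gamma_1,\dots,\Gamma_j\in U\}$, and at most $e^{-2dn}$ when $E$ also requires $\Gamma_1\in F$.

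Put $C_2=(9C_1+2)/|\log\theta|$, which does not depend on $k$. By the first bound with $j=k$, the probability that $\Gamma_1,\dots,\Gamma_k\in U$ and $\nu_1+\dots+\nu_{k-1}>C_2n$ is at most $e^{-n}$. If the sum is at most $C_2n$, then some $j<k$ has $\nu_j\le C_2n/(k-1)$. Choose $k$ so large that $C_1C_2/(k-1)\le d$. By the second bound, the probability that this happens with $\Gamma_1\in F$ and $\Gamma_1,\dots,\Gamma_k\in U$ is at most $ke^{-dn}$. Hence $\Pr(\Gamma_1\in F)$ is exponentially small.

It follows that $D$ has a zero $\gamma^*$, and that $\Gamma_1$ converges to it as claimed. Any $\gamma\in\cG$ lying to the left of $\gamma^*$ has $\ell_\gamma\le G'$, and so equals $\gamma^*$. This gives the result for every $\Gamma_j$.

\emph{Model B with $\beta>v_c$.} Here we delete only the final parts of the paths. Let $D_1,D_2,\dots$ be the diagonals, starting from the lowest. Cut $\Gamma_i$, for $i\le j$, at the first crossing where it meets $D_i$. Afterwards $\Gamma_i$ never returns below $D_i$, while at a contact on a diagonal it is the right-hand path that arrives from below. So no later crossing on $D_i$ is visited by $\Gamma_{i+1},\Gamma_{i+2},\dots$. In particular $\Gamma_{i+1}$ reaches $D_{i+1}$ at most $O(1)$ steps after $\Gamma_i$ is cut. Given $\eta>0$, all the cuts therefore lie within $\eta n$ of $nQ_c$ when the $j$ paths are in a small enough neighbourhood of $\cG$.

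Discard the final parts. Continue the $i$-th path instead along $D_i$ to column $n+1-i$, which is possible by (\ref{yc}), and then up this column. Beyond the cuts the new pieces meet no other path. Give the lowest $j$ rows the rapidity $v'=\alpha+\eta$, and the last $j$ columns the rapidity $v''-\lambda$ with $v''=\beta+\eta$. For small $\eta$ we obtain a configuration of an enlargement $M'$ of $M_j$ with positive weights, and it determines the retained part. Its weight is that of the retained part multiplied by
\[
 \exp\Big(jn\big[\Theta_\beta(1,0)-\Theta_\beta(Q_c)+\Theta_{v''}(1,1)-\Theta_{v''}(1,0)\big]+O(\eta n)\Big).
\]
By Corollary \ref{ratio} the total weight of all retained parts is at most
\[
 Z[M_j]\,e^{jn[G(\alpha)-G(\beta)+\Theta_\beta(Q_c)]+O(\eta n)}
 =Z[M_0]\,e^{-jn\cA^++O(\eta n)} .
\]
The pieces between the cuts and the time $nT_c$ contribute a further factor $e^{O(\eta n)}$. So near $\cG$ the inequality (\ref{delete}) holds with $\cA^+$ in place of $\cA^*$ and an additional error $O(\eta n)$, provided that weights and contacts are counted only after time $nT_c$. The constant in this error depends on $j$ but not on $\eta$, which we choose after $k$. The previous argument now applies with $T_0=T_c$, and with (\ref{defect+}) in place of (\ref{defect}).
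\end{proof}

We can now return to the twenty-vertex model. On the triangle $\mathcal T=\{x\le1,\ y\le1,\ z:=x+y-1\ge0\}$ define
\begin{align}
 \Lambda_\emptyset(\xi)&=(x-1)\varphi(\xi)+y\varphi(u+\xi)+z\varphi(q+\xi)-\Psi(\xi)+\Psi(u+\xi),
\label{La}\\
 \Lambda_V(\xi)&=(x-1)\varphi(\xi)-y\varphi(u-\xi)-z\varphi(q-\xi)-\Psi(\xi)-\Psi(u-\xi).
\label{Lb}
\end{align}
The ranges are $0<\xi<\lambda-u$ for (\ref{La}) and $0<\xi<\min(q,u/2)$ for (\ref{Lb}). Obtain $\Lambda_H$ and its range from $\Lambda_V$ by exchanging $x$ with $y$ and $p$ with $q$. The \emph{$\sigma$-arc} is the envelope $\Lambda_\sigma=\partial_\xi\Lambda_\sigma=0$.

\begin{proposition}\label{main}
Let $s,\lambda$ be as above, let $p,q>0$ with $p+q<\lambda$, and let $\iota\in\{0,1\}$. For every $\varepsilon>0$ there is $c>0$ such that, for large $n$, the following holds with probability at least $1-e^{-cn}$.

For each $\sigma\in\{\emptyset,V,H\}$, consider any vertex whose scaled position lies in $\mathcal T$ at distance at least $\varepsilon$ from the $\sigma$-arc and from the sides of $\mathcal T$. This vertex is $\sigma$-frozen if and only if $\Lambda_\sigma(\xi)>0$ at that position for some $\xi$ in the stated range.

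The three frozen regions of the opposite triangle are given by the half-turn.
\end{proposition}
\begin{proof}
Use Proposition \ref{sweep}(i), with model A for $\sigma=\emptyset$ and model B for $\sigma=V$. The state $\sigma$ becomes the empty state. A vertex is then $\sigma$-frozen exactly when $\Gamma_1$ avoids its sector, that is, when it lies to the right of $\Gamma_1$. By Proposition \ref{curve} we may replace $\Gamma_1$ by $\gamma^*$.

A point to the left of $\gamma^*$ has $\dTh_v<G'(v)$ for all $v\in(v_*,\lambda)$. An interior point of the triangle which is to the right of $\gamma^*$ is to the right of some $Q(v)$, and so has $\dTh_v>G'(v)$ for that $v$. Put $v=\lambda-\xi$, and in A replace $y$ by $1-y$. By (\ref{cross}) and (\ref{Gprime}), $\dTh_v-G'(v)$ becomes (\ref{La}) in A and (\ref{Lb}) in B, with the stated ranges. The case $\sigma=H$ and the opposite triangle follow from the two symmetries.
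\end{proof}

\begin{corollary}\label{sym}
If $p=q$, the three arcs and their images under the half-turn form a closed curve, which is the complete arctic curve. For the uniform measure it is given by (\ref{unif:a}), (\ref{unif:b}) and their reflections.
\end{corollary}
\begin{proof}
Letting $\xi\to0$ in the envelope equations shows that the $\emptyset$-arc and the $V$-arc both end at
\[
 x=1,\qquad y=-\Psi(u)/(\varphi(u)+\varphi(q)).
\]
As $\xi\to q$ on the $V$-arc, the equation $\partial_\xi\Lambda_V=0$ gives $z=O((q-\xi)^2)$. For $q=u/2$ the equation $\Lambda_V=0$ then shows that the arc ends at $(1-y_c,y_c)$, where $y_c=-\Psi(q)/\varphi(q)$. By symmetry the $H$-arc ends at $(y_c,1-y_c)$, and the half-turn exchanges these two points. So the six arcs join up.

In the uniform case $\Psi(t)=\frac43\cot\frac{4t}3-\cot t$, and
\[
 \varphi(\xi)+\varphi(\tfrac\pi4+\xi)=\frac2{\sin2\xi},\qquad
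 \varphi(\tfrac\pi2+\xi)+\varphi(\tfrac\pi4+\xi)=\frac2{\cos2\xi}.
\]
Use also $\varphi(\frac{3\pi}4-t)=\varphi(t)$ and $\sin3a=4\sin a\,\sin(\frac\pi3-a)\sin(\frac\pi3+a)$. Then $\Lambda_\emptyset=0$ becomes (\ref{unif:a}) with $\chi=2\xi$, and $\Lambda_V=0$ becomes (\ref{unif:b}) with $\chi=-2\xi$.
\end{proof}

We end with some special cases. For the uniform measure the curve touches the right side at height $2/(3\sqrt3)$. It has two cusps on the main diagonal, one of them at
\[
 \Big(\frac4{3\sqrt3},\,1-\frac4{3\sqrt3}\Big).
\]
For $s=\sinh$ the arcs are expressed through theta functions, as in \cite{CPZ}. In that regime Proposition \ref{main} gives the outer boundary, and says nothing about an antiferroelectric core.

When $p\ne q$ our result falls short of the whole curve. If $p>q$, say, the $V$-arc is obtained in full and ends tangentially on the main diagonal. The $H$-arc meets the diagonal transversally, at $\xi=u/2$. Its frozen region should continue into the opposite triangle as a small tip, described by the remaining values $u/2<\xi<p$. A tangent line to this tip cannot be prolonged to the boundary within frozen regions, so the proof of Proposition \ref{insert} does not apply to it. The shape of the tip, and of its image under the half-turn, remains open.

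\end{document}
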